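# Static periodic patterns of arbitrary amplitude at a fluid-ferrofluid interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct energy-minimising rolls, rectangles and hexagons on the surface of a ferrofluid at every field strength beyond the Rosensweig instability, with no smallness assumption. The interface is smooth for every monotone, asymptotically linear magnetisation law in the case of rolls. For rectangles and hexagons it is smooth when the limiting permeability is less than 2, in particular for every saturating law. In sufficiently deep fluids it avoids the walls, and we determine the height of its peaks in the strong-field limit. The argument for rolls also proves Larsen's regularity conjecture for the planar optimal design problem.

## 1. Introduction

A ferrofluid rests beneath a non-magnetisable fluid in the slab $\{-d<y<d\}$, and a vertical magnetic field is applied. The magnetisation of the ferrofluid is $\mathbf M(\mathbf H)=m(|\mathbf H|)\mathbf H/|\mathbf H|$, and we write $\mu(s)=1+m(s)/s$. In the dimensionless variables of Groves and Horn [13] there are two parameters, $\beta=1/d$ and $\gamma>0$; strong fields correspond to small $\gamma$. We consider three types of pattern, each periodic in $\mathbf x=(x,z)$ with respect to a lattice $\mathscr L$ and invariant under a group $G$ of rotations about the $y$-axis.

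1. Rolls are independent of $z$ and have period $2\pi/\omega$; here $G$ is trivial.
2. Rectangles have the periods $\frac{2\pi}{\omega}(1,0)$, $\frac{2\pi}{\omega}(0,1)$, and $G$ is generated by the rotation through $\pi/2$.
3. Hexagons have the periods $\frac{2\pi}{\omega}(1,\pm\frac1{\sqrt3})$, and $G$ is generated by the rotation through $\pi/3$.

The instability of the flat interface was discovered by Cowley and Rosensweig [5]. With $\mu_1=\mu(1)$ and $S_1=(\mu_1/(\mu_1+\dot\mu(1)))^{1/2}$, it occurs for $\gamma<\gamma_0$, where
$$\gamma_0=\max_{\mathbf k\in\mathscr L^\star\setminus\{0\}}r(|\mathbf k|),\qquad r(k)=\frac{\mu_1(\mu_1-1)^2k}{\mu_1\coth kd+S_1\coth S_1kd}-k^2,$$
and $\mathscr L^\star$ is the dual lattice. Local bifurcation of periodic patterns was studied by Twombly and Thomas [25] and Beyer [2], and established for general laws by Groves and Horn [13]. Localised patterns and domain walls were constructed in [14, 15]. All these results concern small amplitudes near onset, as does the formal energy method of Gailitis [11].

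The closest work without a smallness assumption is that of Parini and Stylianou [21], who treat a bounded container by a minimax method. Their solutions are weak, their non-triviality statement concerns the potential rather than the interface, and their regularity results are for linear laws.

In this article we treat the whole range of $\gamma$ under the following hypothesis.

**(M)** The map $\xi\mapsto\mu(|\xi|)\xi$ is smooth, $0\le\dot m\le K-1$ for some constant $K$, $\mu_1>1$, and $\mu_\infty=\lim_{s\to\infty}\mu(s)$ exists.

Linear laws and the Langevin law satisfy (M). Every saturating law (one with bounded $m$) has $\mu_\infty=1$, however large its initial susceptibility.

In Section 2 we introduce the energy of the region $E$ occupied by the ferrofluid, normalised to vanish for the flat state. A *ground state* is a minimiser of this energy among regions with the given periodicity and symmetry.

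**Theorem 1.1.** *Assume (M), and fix a type of pattern and $\beta,\omega>0$. A ground state exists for every $\gamma>0$, and the following statements hold.*

*(i) There is a number $\gamma_*$ with $\gamma_0\le\gamma_*\le CK^2(\mu_1-1)^4$, where $C$ is an absolute constant, such that the flat state is the only ground state for $\gamma>\gamma_*$, while for $0<\gamma<\gamma_*$ every ground state has negative energy and is not flat. In the latter case rectangles and hexagons are non-constant in every horizontal direction.*

*(ii) For rolls, and for rectangles and hexagons with $\mu_\infty<2$, the interface is a smooth embedded surface in the open slab, and the ferrohydrostatic equations hold there classically. In the remaining case this is true outside a relatively closed set of Hausdorff dimension less than $2$.*

*(iii) There is a constant $\alpha_*$, independent of $\beta$ and $\gamma$, such that the interface does not touch the walls when $\gamma/\beta>\alpha_*$.*

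We also show that $\gamma_*>\gamma_0$ whenever the small-amplitude branch of [13] enters the region $\gamma>\gamma_0$, as it does when the bifurcation is transcritical (Proposition 3.3).

To describe the amplitude, put $\Psi(s)=\int_0^sm$, $p_0=\Psi(1)+\frac12(\mu_1-1)^2$ and
$$f(\theta)=\min_{h\ge0}\left\{\tfrac12(h-\mu_1)^2+\theta\Psi(h)\right\}-p_0\theta,\qquad Y=\sup_{0<\theta\le1}\frac{f(\theta)-I(\theta)}{\theta}.$$
Here $I(\theta)$ is the least perimeter per unit area of a $G$-invariant periodic planar set with area fraction $\theta$. Let $y_+$ be the least $t\ge0$ with $E\subset\{y<t\}$ up to a null set.

**Theorem 1.2.** *Assume (M). For each $\varepsilon>0$ there is a constant $C_\varepsilon$, independent of $\beta$ and $\gamma$, such that every ground state contains $\{y<-p_0/\gamma\}$ and satisfies*
$$\left|\gamma y_+-\min(\gamma/\beta,\,Y)\right|\le\varepsilon+C_\varepsilon\gamma.$$

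In deep fluids the peaks therefore have height $(Y+o(1))/\gamma$ as $\gamma\to0$. Since $f>0$ on $(0,1)$ and $I$ is proportional to $\omega$, one has $Y>0$ for all sufficiently small $\omega$. For rolls and constant $\mu$ the precise condition is $\omega<\pi\mu(\mu-1)^2/(2(1+\sqrt\mu)^2)$. It holds at the deep-fluid critical wavenumber $\mu(\mu-1)^2/(2(\mu+1))$.

The regularity problem is related to the optimal design problem of Ambrosio and Buttazzo [1] and Lin [19]. Our regularity criterion and dimension estimate adapt the partial regularity theory for that problem [7, 10, 19]. In the plane, Larsen [18] proved that each component of a minimiser is $C^1$ and conjectured full regularity. Lamberti and Lemenant [17] proved the conjecture when the ratio of the two coefficients is less than $4$.

We remove this restriction (Corollary 4.5) by translating an isolated piece of ferrofluid with its magnetisation frozen, as in Earnshaw's theorem [8]. Translations of an isolated piece are also the central idea in Deangelis's recent solution of the Mumford–Shah conjecture [6].

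Some questions remain open. We do not prove that the interface is a connected graph, that $\mathscr L$ is its minimal period lattice, or that ground states lie on the branches found in [13]. We also leave open full regularity of rectangles and hexagons for $\mu_\infty\ge2$. Some restriction is probably necessary there, since formal calculations predict conical tips for linear laws with large $\mu$ [23].

## 2. Mathematical formulation

### (a) The physical problem

Let $\Gamma$ be the periodic base cell, regarded as a torus, and let $S=\Gamma\times(-d,d)$. For rolls we suppress $z$, so that $S$ has dimension $n=2$; otherwise $n=3$. We write $X=(\mathbf x,y)$ and denote the upward unit vector by $\mathbf e$. The magnetic field and the induction satisfy
$$\mathbf H=\nabla u,\qquad \mathbf B=\mathbf H+\chi_E\mathbf M(\mathbf H),\qquad \operatorname{div}\mathbf B=0\ \text{ in }S,\qquad \mathbf B\cdot\mathbf e=\mu_1\ \text{ at }y=\pm d\tag{2.1}$$
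in the weak sense, with $u\in H^1(S)$. The balance of forces at the interface is
$$2\kappa+\gamma y+p_0=\Psi(|\mathbf H|)+\tfrac12(\mathbf M\cdot\mathbf n)^2.\tag{2.2}$$
Here $\mathbf n$ is the outer normal of $E$, $2\kappa=\operatorname{div}\mathbf n$, and traces are taken from inside $E$. The outer trace of the field is $\mathbf H+(\mathbf M\cdot\mathbf n)\mathbf n$. Using this fact, one finds that for $E=\{y<\eta(\mathbf x)\}$ these are the equations of [13], with $u=\phi+y$ below and $u=\phi'+\mu_1y$ above the interface.

### (b) Variational formalism

We use sets of finite perimeter [20], writing $P$ for the perimeter and $\partial E$ for the support of the perimeter measure. A set $E\subset\Gamma\times\mathbb R$ of finite perimeter is *admissible* if it is $G$-invariant and $\{y<-d\}\subset E\subset\{y<d\}$. Any part of the interface lying on a wall is thus counted, and $P(E)\ge|\Gamma|$. The flat state is $E_0=\{y<0\}$.

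Put $W(\xi)=\frac12|\xi|^2+\Psi(|\xi|)$ and $W_E(X,\xi)=\frac12|\xi|^2+\chi_E(X)\Psi(|\xi|)$, and denote Legendre transforms in $\xi$ by a star. By (M),
$$\mathrm{Id}\le D^2W_E\le K\,\mathrm{Id},\qquad 0\le W^*(\xi)\le\tfrac12|\xi|^2,\qquad \tfrac12\mu_1^2-W^*(\mu_1\mathbf e)=p_0.$$
For solenoidal $\mathbf B\in L^2(S)$ with $\mathbf B\cdot\mathbf e=\mu_1$ on the walls, define
$$\mathcal E(E,\mathbf B)=P(E)-|\Gamma|+\gamma\int_{E\triangle E_0}|y|+\int_S\big(W_E^*(\mathbf B)-W_E^*(\mu_1\mathbf e)\big).\tag{2.3}$$
The *energy* of $E$ is $\mathcal E(E)=\min_{\mathbf B}\mathcal E(E,\mathbf B)$. The minimising field is the unique solution of (2.1), so it is $G$-invariant. By convex duality, with $w=u-\mu_1y$, the minimum of the last integral in (2.3) is $p_0|E\cap S|-\mathcal G(E)$, where
$$\mathcal G(E)=\min_{w\in H^1(S)}\int_S\left(\tfrac12|\nabla w|^2+\chi_E\Psi(|\mu_1\mathbf e+\nabla w|)\right).\tag{2.4}$$

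Now move $E$ by the flow of a vector field $\mathbf V\in C_c^\infty(S)$, and transport the minimising $\mathbf B$ by the Piola transform. The derivative of (2.3) is
$$\int_{\partial^*E}\operatorname{div}_\tau\mathbf V+\int_E\operatorname{div}\big((\gamma y+p_0)\mathbf V\big)+\int_S\big(\mathbf H\otimes\mathbf B-W_E(\mathbf H)\mathrm{Id}\big):\nabla\mathbf V.\tag{2.5}$$
Suppose that $\partial E$ is $C^1$ and that $\mathbf H$ is continuous up to it from each side. The tensor in the last integral is divergence-free in each phase, so this integral equals
$$-\int_{\partial E}\left(\Psi(|\mathbf H|)+\tfrac12(\mathbf M\cdot\mathbf n)^2\right)\mathbf V\cdot\mathbf n.$$
The vanishing of (2.5) is therefore the weak form of (2.2).

### (c) Estimates for the magnetic field

We repeatedly use Campanato's iteration lemma [12, Chapter III]. It states that a nonnegative nondecreasing function with $\Phi(\rho)\le A((\rho/r)^a+\epsilon)\Phi(r)+A'r^b$ for $\rho\le r\le r_0$, where $0<b<a$ and $\epsilon$ is sufficiently small, satisfies $\Phi(\rho)\le C((\rho/r_0)^b\Phi(r_0)+A'\rho^b)$.

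**Lemma 2.1.** *Let $F$ be measurable and let $u$ solve $\operatorname{div}\nabla_\xi W_F(X,\nabla u)=0$ in a ball $B_r$.*

*(i) There are $p>2$ and $C$, depending only on $K$, such that $\|\nabla u\|_{L^p(B_{r/2})}\le Cr^{n/p-n/2}\|\nabla u\|_{L^2(B_r)}$.*

*(ii) If $\partial F$ is empty or a $C^{1,\delta}$ hypersurface, then $\nabla u$ is Hölder continuous up to it from each side, and $\sup_{B_{r/2}}|\nabla u|^2\le Cr^{-n}\int_{B_r}|\nabla u|^2$. The constant depends only on $K$ and the scale-invariant $C^{1,\delta}$ character of $\partial F$.*

*(iii) If $F$ is arbitrary, $F'$ is as in (ii), $\tau\le\frac14$ and $\sigma=1-2/p$, then*
$$\int_{B_{\tau r}}|\nabla u|^2\le C\left(\tau^n+\big(r^{-n}|(F\triangle F')\cap B_r|\big)^\sigma\right)\int_{B_r}|\nabla u|^2.$$

*Proof.* Part (i) is Meyers's estimate [12, Chapter V].

For (ii) we use the method of laminates (cf. [4]). Rescale and flatten $\partial F$ locally. The equation becomes $\operatorname{div}\mathbf A(\mathbf x,y,\nabla u)=0$, where $\mathbf A$ vanishes at $\xi=0$, is Lipschitz and strongly monotone in $\xi$, and depends on $y$ only through its sign. Moreover
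$$|\mathbf A(\mathbf x,y,\xi)-\mathbf A(\mathbf x',y,\xi)|\le C|\mathbf x-\mathbf x'|^\delta|\xi|.$$
The vector $U=(\nabla_{\mathbf x}u,\mathbf A\cdot\mathbf e)$ is a bi-Lipschitz function of $\nabla u$.

In a ball $B_s$, freeze $\mathbf x$ at the centre and let $v$ solve the frozen equation with the boundary values of $u$. Let $U_v$ be the corresponding vector. Monotonicity gives $\int_{B_s}|U-U_v|^2\le Cs^{2\delta}\int_{B_s}|U|^2$.

By difference quotients, the components of $\nabla_{\mathbf x}v$ solve a uniformly elliptic linear equation with measurable coefficients. The equation for $v$ expresses $\partial_y(\mathbf A\cdot\mathbf e)$ through tangential derivatives, so $|\nabla U_v|\le C|\nabla\nabla_{\mathbf x}v|$. De Giorgi's theorem and the Caccioppoli and Poincaré inequalities now give, for some $\delta_1>0$,
$$\inf_c\int_{B_\rho}|U_v-c|^2\le C(\rho/s)^{n+2\delta_1}\inf_c\int_{B_s}|U_v-c|^2.$$
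In particular $U_v$ is locally bounded. Campanato's lemma yields first $\int_{B_\rho}|U|^2\le C\rho^{n-\delta}$ and then the Hölder continuity of $U$, with constants proportional to $\int|\nabla u|^2$. This proves (ii).

For (iii), let $v$ solve the equation for $F'$ in $B_{r/2}$ with the boundary values of $u$. Then
$$\int_{B_{r/2}}|\nabla(u-v)|^2\le K^2\int_{(F\triangle F')\cap B_{r/2}}|\nabla u|^2.$$
Apply Hölder's inequality and (i) to the right-hand side, and (ii) to $v$. ∎

**Lemma 2.2.** *There are $c,C>0$, depending only on the law and the lattice, such that the solution of (2.1) for any admissible set $F$ satisfies $\int_{S\cap\{|y-t|<1\}}|\mathbf H|^2\le C$ for all $t$. If $F\subset\{y<t\}$ with $0\le t\le d-1$, then $w=u-\mu_1y$ satisfies*
$$\int_{S\cap\{y>t\}}(|\nabla w|+|\nabla w|^2)\le C,\qquad |\nabla w|\le Ce^{-c(y-t)}\quad\text{for }y\ge t+1.$$

*Proof.* Let $\bar u(y)$ be the horizontal mean of $u$, and let $\varpi=e^{-\delta|y-t|}$. The horizontal mean of $\mathbf B\cdot\mathbf e$ is $\mu_1$ at every height. Testing (2.1) with $\varpi(u-\bar u)$ and using Poincaré's inequality on $\Gamma$, we obtain
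$$\int\varpi|\mathbf H|^2\le\int\varpi\,\mathbf B\cdot\mathbf H\le\mu_1\int\varpi|\mathbf H|+C\delta\int\varpi|\mathbf H|^2.$$
A small fixed $\delta$ gives the first claim. In the second case $w$ is harmonic for $y>t$ and $w_y=0$ at $y=d$. Its Fourier modes are multiples of $\cosh(|\mathbf k|(d-y))e^{i\mathbf k\cdot\mathbf x}$, which gives the remaining estimates. ∎

## 3. Existence theory

Along a minimising sequence for (2.3), the perimeters and the $L^2$ norms of the fields are bounded. A subsequence of the sets therefore converges in $L^1$, and the fields converge weakly. The magnetic term is lower semicontinuous, because $\int W_E^*(\mathbf B)=\sup_{\xi\in L^2}\int(\mathbf B\cdot\xi-W_E(\xi))$. Hence a ground state exists for every $\gamma>0$.

**Lemma 3.1.** *If $\gamma<\gamma_0$, some admissible set has negative energy.*

*Proof.* Choose $\mathbf k\in\mathscr L^\star\setminus\{0\}$ with $r(k)>\gamma$, where $k=|\mathbf k|$, and put $\eta=\sum_{g\in G}\cos(g\mathbf k\cdot\mathbf x)$. Take
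$$E=\{y<s\eta\},\qquad \mathbf B=\mu_1\mathbf e+sc\big(\zeta(y)\eta\,\mathbf e+k^{-2}\dot\zeta(y)\nabla\eta\big),$$
where $\zeta=\sinh k(d-y)/\sinh kd$ for $y>0$ and $\zeta=\sinh S_1k(d+y)/\sinh S_1kd$ for $y<0$. This field is solenoidal and satisfies the wall conditions.

We have $\nabla W^*(\mu_1\mathbf e)=\mathbf e$, and $D^2W^*(\mu_1\mathbf e)$ has horizontal eigenvalue $1/\mu_1$ and vertical eigenvalue $S_1^2/\mu_1$. Taylor expansion gives
$$\mathcal E(E,\mathbf B)=\frac{s^2}2\|\eta\|_2^2\left(k^2+\gamma-2(\mu_1-1)c+\frac{\mu_1\coth kd+S_1\coth S_1kd}{\mu_1k}\,c^2\right)+o(s^2).$$
The minimum of the bracket over $c$ is $\gamma-r(k)<0$. ∎

**Lemma 3.2.** *If $\gamma\ge CK^2(\mu_1-1)^4$, where $C$ is a suitable absolute constant, then every admissible set has nonnegative energy.*

*Proof.* Put $v=\chi_E-\chi_{E_0}$ and $\mathbf B=\mu_1\mathbf e+\mathbf b$. The horizontal means of $\mathbf b\cdot\mathbf e$ vanish. By uniform convexity, the last integral in (2.3) is therefore at least
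$$-(\mu_1-1)\int v\,\mathbf b\cdot\mathbf e+\frac1{2K}\int|\mathbf b|^2\ge-\tfrac12K(\mu_1-1)^2Q,$$
where $Q$ is the squared $L^2(\Gamma\times\mathbb R)$ norm of the solenoidal part of $v\mathbf e$. Writing $T_t=e^{t\Delta/2}$ and using the Fourier transform, we find that $Q=\int_0^\infty\|\nabla_{\mathbf x}T_tv\|_2^2\,dt$.

Let $\nu$ be the perimeter measure of $E$, let $n_y=\mathbf n\cdot\mathbf e$, and put $e_t=T_t((1-n_y)\nu)$. Then $\int e_t=P(E)-|\Gamma|$. Since $|\nabla T_t\chi_E|\le Ct^{-1/2}$, we have $T_t\nu\le e_t+Ct^{-1/2}$. The horizontal part of $\mathbf n$ has squared length at most $2(1-n_y)$, so the Cauchy–Schwarz inequality gives
$$|\nabla_{\mathbf x}T_tv|^2\le\min\{Ct^{-1},\,2e_t(e_t+Ct^{-1/2})\}\le Ct^{-1/2}e_t.$$
On the other hand, Young's inequality in $y$ and then in $\mathbf x$ gives
$$\|\nabla_{\mathbf x}T_tv\|_2^2\le Ct^{-3/2}\int_\Gamma\Big(\int|v|\,dy\Big)^2\le4Ct^{-3/2}\int_{E\triangle E_0}|y|.$$
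Using the first bound for $t<\delta^2$ and the second for $t>\delta^2$, we obtain
$$Q\le C\delta\,(P(E)-|\Gamma|)+C\delta^{-1}\int_{E\triangle E_0}|y|.$$
It remains to take $\delta^{-1}=CK(\mu_1-1)^2$. ∎

*Proof of Theorem 1.1(i).* Let $\gamma_*$ be the infimum of those $\gamma>0$ for which $\mathcal E\ge0$ on all admissible sets. Lemmas 3.1 and 3.2 give the stated bounds. For $E\neq E_0$ the energy is strictly increasing in $\gamma$. Hence $E_0$ is the only ground state for $\gamma>\gamma_*$, and the minimum energy is negative for $\gamma<\gamma_*$.

If $\chi_E$ depends only on $y$, then $\mathbf B=\mu_1\mathbf e$ solves (2.1) and $\mathcal E(E)\ge0$. A rectangular or hexagonal pattern that is constant in one horizontal direction is, by symmetry, constant in two, and so depends only on $y$. ∎

**Proposition 3.3.** *In the setting of [13], suppose that the bifurcating branch $(\gamma(s),\eta_s)$ satisfies $\gamma(s)>\gamma_0$ for all small $s$ of one sign. Then $\gamma_*>\gamma_0$.*

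*Proof.* We may assume that the sign is positive. Put $N(s)=\frac12\int_\Gamma\eta_s^2$, so that $\dot N(s)>0$ for small $s>0$. Since the branch consists of critical points, $\frac{d}{ds}\mathcal E_{\gamma(s)}(\eta_s)=\dot\gamma(s)N(s)$. Hence
$$\mathcal E_{\gamma_0}(\eta_s)=\int_0^s\dot\gamma N-(\gamma(s)-\gamma_0)N(s)=-\int_0^s(\gamma-\gamma_0)\dot N<0.$$
This inequality persists when $\gamma_0$ is replaced by a slightly larger number. ∎

The next lemma allows us to use competitors without symmetry.

**Lemma 3.4.** *Let $E$ be a ground state and put $q=\gamma y+p_0+W^*(\mathbf B)-\frac12|\mathbf B|^2$. Every set $F$ of finite perimeter with $\{y<-d\}\subset F\subset\{y<d\}$ satisfies*
$$P(E)\le P(F)+\int_S(\chi_F-\chi_E)q.\tag{3.1}$$
*Moreover $\gamma y+p_0-\frac12K^2|\mathbf H|^2\le q\le\gamma y+p_0$, and (2.5) vanishes for every $\mathbf V\in C_c^\infty(S)$.*

*Proof.* For $G$-invariant $F$, (3.1) is the inequality $\mathcal E(E,\mathbf B)\le\mathcal E(F,\mathbf B)$. In general, apply it to the superlevel sets of $|G|^{-1}\sum_g\chi_{gF}$ and integrate over the levels, using the coarea formula and the invariance of $q$. The bounds on $q$ follow from $0\le W^*(\mathbf B)\le\frac12|\mathbf B|^2$ and $|\mathbf B|\le K|\mathbf H|$.

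Finally, (2.5) vanishes for $G$-equivariant $\mathbf V$ by minimality. It is linear in $\mathbf V$ and unchanged when $\mathbf V$ is averaged over $G$, so it vanishes for all $\mathbf V$. ∎

## 4. Regularity of the interface

### (a) A regularity criterion

By Lemma 3.4 there is a constant $\Lambda$ such that a ground state satisfies
$$P(E;B_r)\le P(F;B_r)+\Lambda\int_{E\triangle F}(1+|\mathbf H|^2)\tag{4.1}$$
whenever $E\triangle F\Subset B_r\Subset S$. Define
$$\varphi(X,r)=r^{1-n}\int_{B_r(X)}(1+|\mathbf H|^2).$$
We use Tamanini's theorem [24]: if $n\le7$, $0<\delta<\frac12$ and $P(E;B_\rho)\le P(F;B_\rho)+C\rho^{n-1+2\delta}$ for all small balls in an open set and all $F$ with $E\triangle F\Subset B_\rho$, then $\partial E$ is a $C^{1,\delta}$ hypersurface in that set.

**Lemma 4.1.** *Suppose that $E$ and $\mathbf H=\nabla u$ satisfy (4.1) and the equation in Lemma 2.1 in an open set. There is $\varepsilon_0=\varepsilon_0(K,\Lambda)>0$ such that $\partial E$ is $C^{1,\delta}$ near $X$, for some $\delta>0$, whenever $\varphi(X,r)\le\varepsilon_0$ for some ball $B_r(X)$ in that set. The set of points near which $\partial E$ is not $C^{1,\delta}$ is relatively closed and has Hausdorff dimension less than $n-1$.*

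*Proof.* We claim that there are $\tau,\varepsilon_1>0$ such that
$$\varphi(X,r)\le\varepsilon_1\quad\Longrightarrow\quad\varphi(X,\tau r)\le\tfrac12\varphi(X,r).$$
Consider any sequence of configurations and balls along which $\varphi\to0$, and rescale the balls to $B_1$. By (4.1), a subsequence of the sets converges in $L^1_{\rm loc}$ to a perimeter minimiser in $B_1$. Since $n\le3$, its boundary is smooth, with universal bounds in $B_{3/4}$. Lemma 2.1(iii) gives $\varphi(X,\tau r)\le(C\tau+o(1))\varphi(X,r)$ for $\tau\le\frac18$, with $C=C(K)$. Fixing $\tau$ with $C\tau<\frac12$ proves the claim by contradiction.

Take $\varepsilon_0=2^{1-n}\varepsilon_1$. The claim can be iterated at every centre $X'\in B_{r/2}(X)$, starting from the radius $r/2$, and gives $\varphi(X',\rho)\le C\rho^{2\delta}$. Tamanini's theorem therefore applies.

At any other point, Hölder's inequality gives $\int_{B_r}(1+|\mathbf H|)^p\ge cr^{n-p/2}$ for all small $r$, where $p\in(2,4)$ is as in Lemma 2.1(i). By Vitali's covering theorem, these points form a set of dimension at most $n-p/2$. ∎

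Where the interface of a ground state is $C^{1,\delta}$, it is smooth. Indeed, Lemma 2.1(ii) makes the right-hand side of (2.2) Hölder continuous, and (2.2) holds weakly by Lemma 3.4. The interface is therefore $C^{2,\delta'}$. After flattening, Schauder theory for the linear transmission problems satisfied by the tangential derivatives of $u$ [16, Chapter 3] gives one more derivative of $u$ on each side. These two steps can be repeated indefinitely.

To prove Theorem 1.1(ii), it thus remains to verify the hypothesis of Lemma 4.1 at every point in the two cases stated. We use the following monotonicity argument of Piccinini and Spagnolo [22] (see also [3, 17]).

**Lemma 4.2.** *Let $\operatorname{div}(a\nabla v)=0$ in $B_r$, where the scalar $a$ is bounded and uniformly positive. Suppose that, for almost every $\rho<r$ and all $g\in H^1(\partial B_\rho)$,*
$$\inf_c\int_{\partial B_\rho}a(g-c)^2\le(\rho/k)^2\int_{\partial B_\rho}a|\nabla_\tau g|^2.$$
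*Then $\rho^{-2k}\int_{B_\rho}a|\nabla v|^2$ is nondecreasing.*

*Proof.* The function $J(\rho)=\int_{B_\rho}a|\nabla v|^2$ equals $\int_{\partial B_\rho}a(v-c)\partial_\rho v$ for every constant $c$. The Cauchy–Schwarz inequality gives $J\le\rho\dot J/(2k)$. ∎

### (b) Rectangles and hexagons

Suppose that $\mu_\infty<2$. Choose $s_0$ and $K'\in(1,2)$ with $\mu(s)\le K'$ for $s\ge s_0$. Put $a=\mu(|\mathbf H|)$ on $E\cap\{|\mathbf H|>s_0\}$ and $a=1$ elsewhere. Then $1\le a\le K'$, and $\mathbf B-a\mathbf H$ is bounded.

Let $v$ solve $\operatorname{div}(a\nabla v)=0$ in $B_r\Subset S$ with the boundary values of $u$, so that $\int_{B_r}a|\nabla(u-v)|^2\le Cr^3$. The first positive eigenvalue of the unit sphere is $2$, so Lemma 4.2 applies with $k=(2/K')^{1/2}\in(1,\frac32)$. Hence
$$\int_{B_\rho}|\mathbf H|^2\le C(\rho/r)^{2k}\int_{B_r}|\mathbf H|^2+Cr^3.$$
Since $2k>2$, Campanato's lemma shows that $\varphi(X,\rho)\to0$ as $\rho\to0$ at every point of $S$. Lemma 4.1 applies.

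### (c) Rolls

Now let $n=2$. For a constant $\mu\ge1$, a set $A\subset\mathbb R^2$ and a solenoidal field $\mathbf B$, put $a=1+(\mu-1)\chi_A$ and $\mathbf H=\mathbf B/a$. We call $(A,\mathbf B)$ a *planar minimiser* if it minimises
$$P(A)+\int\frac{|\mathbf B|^2}{2a}\tag{4.2}$$
in every disc, under compactly supported changes of $A$ and of the stream function of $\mathbf B$. In particular $\mathbf H$ is then a gradient, say $\mathbf H=\nabla u$.

**Lemma 4.3.** *Suppose that a ground state has $\varphi(X_0,r)>\varepsilon_0$ for all small $r$ at some $X_0\in S$. Then there is a planar minimiser with $\mu=\mu_\infty$ and*
$$\varepsilon_0R\le\int_{B_R}|\mathbf H|^2\le CR\qquad\text{for all }R>0.\tag{4.3}$$

*Proof.* Translate $X_0$ to the origin. Compare $E$ with $E\cup B_r$, and replace $\mathbf B$ in $B_r$ by the solenoidal field $\mathbf B'$ that minimises $\int_{B_r}W^*$ with the same normal trace. Since $W_E^*\ge W^*$ and $W^*$ is uniformly convex,
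$$P(E;B_r)+\frac1{2K}\int_{B_r}|\mathbf B-\mathbf B'|^2\le Cr.$$
Lemma 2.1(ii) applies to $\mathbf B'$, so $\int_{B_\rho}|\mathbf B|^2\le C(\rho/r)^2\int_{B_r}|\mathbf B|^2+Cr$. By Campanato's lemma, $\int_{B_r}|\mathbf B|^2\le Cr$.

Let $r_j\to0$, $E_j=E/r_j$ and $\mathbf B_j=r_j^{1/2}\mathbf B(r_j\,\cdot)=\nabla^\perp\psi_j$, and define $\mathbf H_j$ in the same way. Along a subsequence, $E_j\to A$ in $L^1_{\rm loc}$ and $\psi_j\rightharpoonup\psi$ in $H^1_{\rm loc}$.

Put $a_j=1+(\mu_\infty-1)\chi_{E_j}$. Since $\mu(s)\to\mu_\infty$, we have $\mathbf H_j-\mathbf B_j/a_j\to0$ in $L^2_{\rm loc}$. Testing $\operatorname{curl}\mathbf H_j=0$ with $\zeta(\psi_j-\psi)$, where $\zeta$ is a cut-off function, shows that $\mathbf B_j\to\nabla^\perp\psi$ strongly in $L^2_{\rm loc}$. This gives (4.3).

After division of the energy by $r_j$, the rescaled magnetic density differs from $|\xi|^2/(2a_j)$ by $o(1)(1+|\xi|^2)$, and the remaining volume terms are $O(r_j)$. Let $(A',\psi+\phi)$ be a competitor for the limit. Choose a disc $B_\rho$ compactly containing the changes, such that $\int_{\partial B_\rho}|\chi_{E_j}-\chi_A|\to0$ along a subsequence. Compare $(E_j,\psi_j)$ with
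$$\big((A'\cap B_\rho)\cup(E_j\setminus B_\rho),\ \psi_j+\phi\big)$$
and let $j\to\infty$. This proves that the limit is a planar minimiser. ∎

The following proposition completes the proof of Theorem 1.1(ii).

**Proposition 4.4.** *No planar minimiser satisfies (4.3).*

*Proof.* Suppose that one does. The lower bound shows that $\mathbf H$ is unbounded near $0$, so $\mu>1$ and $0\in\partial A$.

Comparison with $\mathbf B$ held fixed shows that (4.1) holds. By Lemma 4.1, $\partial A$ is a $C^1$ curve outside a set of zero length. Thus $\partial A$ has locally finite length and agrees with $\partial^*A$ up to a set of zero length. The closed support $N$ of $\chi_A$ agrees with $A$ up to a null set, and $\partial N\subset\partial A$.

*Step 1. If $Q$ is an open half-plane, then $Q\setminus N$ has no bounded component.*

Such a component $V$ would have finite perimeter, and almost every point of $\partial^*V\cap Q$ would lie in $\partial^*A$. Adding $V$ to $A$ changes the perimeter by at most
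$$\mathcal H^1(\partial^*V\cap\partial Q)-\mathcal H^1(\partial^*V\cap Q).$$
This is negative, by the divergence theorem applied to the constant normal of $Q$. The integral in (4.2) does not increase, which contradicts minimality.

*Step 2. Every component of $N\cap\overline{B_R}$ is convex.*

Let $X_1,X_2$ lie in one component, and suppose that a point $X$ of the segment between them is not in $N$. By Step 1, $X$ can be joined to $\partial B_R$ by a simple polygonal arc avoiding $N$ on each side of the line through $X_1$ and $X_2$. The two arcs form a cross-cut of the disc which meets that line only at $X$. It separates $X_1$ from $X_2$, a contradiction.

*Step 3. No nonempty proper subset $Z$ of $N$ is both compact and relatively open.*

Suppose that $Z$ is such a set. Then $Z$ and $N\setminus Z$ have positive measure and lie at a positive distance from each other. Also $\mathbb R^2\setminus Z$ is connected, since a bounded component would contain a bounded component of $\mathbb R^2\setminus N$, contrary to Step 1.

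Put $\mathbf M=(\mu-1)\chi_A\mathbf H$ and $\mathbf M_1=\chi_Z\mathbf M$. Take the Helmholtz decomposition $\mathbf M_1=\mathbf B_1-\mathbf H_1$ in $L^2(\mathbb R^2)$, with $\mathbf B_1$ solenoidal and $\mathbf H_1$ a gradient. Both fields are harmonic outside $Z$ and are $O(|X|^{-2})$ at infinity. The field $\mathbf H_2=\mathbf H-\mathbf H_1$ is a gradient, and it is divergence-free, hence harmonic, near $Z$.

For a small vector $\mathbf t$, let $A^{\mathbf t}=(A\setminus Z)\cup(Z+\mathbf t)$. Define $\mathbf M^{\mathbf t},\mathbf H^{\mathbf t},\mathbf B^{\mathbf t}$ by translating the parts $\mathbf M_1,\mathbf H_1,\mathbf B_1$ through $\mathbf t$ and leaving the remainders fixed. Then $\mathbf B^{\mathbf t}=\mathbf H^{\mathbf t}+\mathbf M^{\mathbf t}$ is solenoidal, and the perimeter is unchanged. Moreover $\mathbf B^{\mathbf t}-\mathbf B=\nabla^\perp\phi$, with $\phi=O(|X|^{-2})$ and $\nabla\phi=O(|X|^{-3})$. By (4.3) we may cut $\phi$ off at a large radius and pass to the limit. The resulting change in (4.2) is therefore nonnegative, and $\int\mathbf H_2\cdot\nabla^\perp\phi=0$.

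With $a^{\mathbf t}$ the coefficient belonging to $A^{\mathbf t}$, we have the pointwise identity
$$\frac{|\mathbf B^{\mathbf t}|^2}{2a^{\mathbf t}}=\frac12|\mathbf H^{\mathbf t}|^2+\frac{|\mathbf M^{\mathbf t}|^2}{2(\mu-1)}-\chi_{A^{\mathbf t}}\frac{|\mathbf M^{\mathbf t}-(\mu-1)\mathbf H^{\mathbf t}|^2}{2\mu(\mu-1)}.$$
The last term vanishes for $\mathbf t=0$, and the middle term makes no contribution to the change in energy. Put $J(\mathbf t)=-\int\mathbf H_2(X+\mathbf t)\cdot\mathbf M_1(X)\,dX$. Then
$$\frac12\int\big(|\mathbf H^{\mathbf t}|^2-|\mathbf H|^2\big)=\int\mathbf H_2\cdot\big(\mathbf H_1(\cdot-\mathbf t)-\mathbf H_1\big)=J(\mathbf t)-J(0),$$
and minimality gives
$$\frac1{2\mu(\mu-1)}\int_{A^{\mathbf t}}|\mathbf M^{\mathbf t}-(\mu-1)\mathbf H^{\mathbf t}|^2\le J(\mathbf t)-J(0).$$
The function $J$ is harmonic near $0$ and has a minimum there, so it is constant. Thus $\mathbf M^{\mathbf t}=(\mu-1)\mathbf H^{\mathbf t}$ on $A^{\mathbf t}$.

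On $A\setminus Z$ this says that $\mathbf H_1(\cdot-\mathbf t)=\mathbf H_1$ for all small $\mathbf t$. Hence $\nabla\mathbf H_1$ vanishes on a set of positive measure. By analyticity and decay, $\mathbf H_1=0$ in the connected set $\mathbb R^2\setminus Z$.

It follows that $\mathbf H_1$ is the gradient of a function supported in $Z$, so that $\int\mathbf B\cdot\mathbf H_1=\int\mathbf H_2\cdot\mathbf H_1=0$. Since $\mathbf B=\mu(\mathbf H_1+\mathbf H_2)$ on $Z$, we find that $\mathbf H_1=0$ everywhere. Then $\mathbf M_1$ is solenoidal with compact support, and
$$0=\int\mathbf M_1\cdot\mathbf H=(\mu-1)\int_Z|\mathbf H|^2.$$
Deleting $Z$ from $A$ therefore lowers the perimeter and leaves the integral in (4.2) unchanged. This is a contradiction.

*Step 4. Near $0$, the set $N$ coincides with a convex set.*

If $N$ is bounded, it is connected by Step 3 and convex by Step 2. Suppose that it is unbounded. A component of the compact set $N\cap\overline{B_2}$ that missed $\partial B_2$ would lie in an open and closed subset missing $\partial B_2$, which Step 3 forbids. So every component meets $\partial B_2$.

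If at least two components meet $B_1$, each of them contributes a point of $\partial N$ to every circle $\partial B_\rho$ with $1<\rho<2$. Since $\partial N\cap B_2$ has finite length, only finitely many components meet $B_1$. They are disjoint, compact and convex, and the claim follows.

*Step 5. Conclusion.*

The convex set in Step 4 has interior points and has $0$ on its boundary. Every sufficiently small circle centred at $0$ therefore meets $N$ in a single arc, of angle $\vartheta$ say. A number $k^2>0$ is an eigenvalue of the periodic problem $-(ag')'=k^2ag$ on the unit circle precisely when the trace of the monodromy matrix,
$$2\cos2\pi k-(\mu+\mu^{-1}-2)\sin k\vartheta\,\sin k(2\pi-\vartheta),$$
equals $2$. This trace is less than $2$ for $0<k\le\frac12$, and at most $-2$ for $k=\frac12$. By continuity there is $k_0>\frac12$, independent of $\vartheta$, such that no eigenvalue lies in $(0,k_0^2)$. Lemma 4.2 gives $\int_{B_r}|\mathbf H|^2=O(r^{2k_0})=o(r)$, contradicting (4.3). ∎

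**Corollary 4.5.** *Let $\Omega\subset\mathbb R^2$ be a bounded domain and $0<\sigma_1<\sigma_2$. Suppose that $(E,v)$ minimises*
$$P(E;\Omega)+\int_\Omega\big(\sigma_1\chi_E+\sigma_2(1-\chi_E)\big)|\nabla v|^2$$
*with $|E|$ and the boundary values of $v$ prescribed. Then $\partial E$ is locally a $C^{1,\delta}$ curve throughout $\Omega$.*

*Proof.* By Esposito and Fusco [9, Theorem 1], the volume constraint may be replaced by a penalty bounded by $\Lambda|E\triangle F|$ for a competitor $F$. The functional is (4.2) with $\mathbf B=(2\sigma_2)^{1/2}\nabla^\perp v$ and $\mu=\sigma_2/\sigma_1$. The proofs of Lemmas 4.1 and 4.3 use only local minimality up to such a volume term, so they apply together with Proposition 4.4. ∎

## 5. The height of the patterns

In this section constants are independent of $\beta$ and $\gamma$. Let $E$ be a ground state, let $\theta(y)$ be the area fraction of its section at height $y$, and put $V(t)=|E\cap\{y>t\}|$. The minimiser $h(\theta)$ in the definition of $f$ lies in $[1,\mu_1]$ and satisfies $h+\theta m(h)=\mu_1$.

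*Proof of Theorem 1.2.* Put $F=E\cup\{y<-p_0/\gamma\}$. Then $P(F)\le P(E)$ and $q<0$ on $F\setminus E$, so (3.1) shows that $F=E$. This is the first assertion.

*Step 1. Removing the top.* Let $0<t<d-1$ and $F=E\cap\{y<t\}$, and let $w$ be the minimiser in (2.4) for $F$. Test $\mathcal G(E)$ with $w+k(y)$, where $\dot k=h(\theta(y))-\mu_1$ for $y>t$ and $\dot k=0$ for $y<t$. The horizontal means of $w_y$ vanish for $y>t$, so
$$\mathcal G(E)-\mathcal G(F)\le|\Gamma|\int_t^d\big(f(\theta)+p_0\theta\big)\,dy+C\int_{E\setminus F}(|\nabla w|+|\nabla w|^2).$$
For almost every $t$, slicing gives $P(E)-P(F)\ge|\Gamma|\int_t^dI(\theta)\,dy-|\Gamma|\theta(t)$. Using $\mathcal E(E)\le\mathcal E(F)$, the inequality $f-I\le Y\theta$ and Lemma 2.2, we obtain
$$(\gamma t-Y)V(t)\le|\Gamma|\theta(t)+C\int_{E\setminus F}(|\nabla w|+|\nabla w|^2)\le C_1.\tag{5.1}$$

*Step 2. Layers containing little ferrofluid are empty.* Fix $r_0\le1$ smaller than the injectivity radius of $\Gamma$. Let $B_{r_0}(X)\subset S\cap\{y>0\}$, and put $v(r)=r^{-n}|E\cap B_r(X)|$ and $\varphi(r)=\varphi(X,r)$. Lemma 2.1(iii) with $F'=\emptyset$ gives
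$$\varphi(\tau r)\le C\big(\tau+\tau^{1-n}v(r)^\sigma\big)\varphi(r),\qquad\tau\le\tfrac14.$$
Apply (3.1) to $E\setminus B_\rho(X)$, noting that $-q\le\frac12K^2|\mathbf H|^2$ for $y>0$. Choose $\rho\in(r/4,r/2)$ with $\mathcal H^{n-1}(E\cap\partial B_\rho)\le4r^{n-1}v(r)$. The isoperimetric inequality then gives
$$v(\tau r)\le C\tau^{-n}\big(v(r)+\varphi(r)\big)^{n/(n-1)}.$$
Hence there are $\tau,\varepsilon_2>0$ such that $v+\varphi$ is at least halved on passing from $r$ to $\tau r$, provided that $v(r)+\varphi(r)\le\varepsilon_2$.

By Lemma 2.2, $\varphi(r_0)\le C$. The estimate for $\varphi$ therefore shows that this smallness condition holds at some fixed radius if $|E\cap B_{r_0}(X)|\le\delta_0$, for a suitable $\delta_0>0$. In that case $X$ is not a density point of $E$. Consequently, if a layer $\{s<y<s+\ell+2\}\subset S\cap\{y>0\}$ contains ferrofluid of volume at most $\delta_0$, then $E$ is null in $\{s+1<y<s+\ell+1\}$.

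*Step 3. The upper bound.* Put $t_0=(Y+\varepsilon)/\gamma$ and $J=\lceil C_1/(\varepsilon\delta_0)\rceil$, and let $\ell\ge2$. We claim that $y_+\le t_0+J(\ell+2)$ for a suitable $\ell=\ell(\varepsilon)$. We may assume that this number is less than $d$.

By (5.1), $V(t_0)\le C_1/\varepsilon$. One of the $J$ consecutive layers of thickness $\ell+2$ above $t_0$ therefore contains volume at most $\delta_0$, and Step 2 provides an empty layer of thickness $\ell$. Apply (5.1) with $t$ within unit distance of the bottom of this layer. Then $\theta(t)=0$, and Lemma 2.2 gives
$$\varepsilon V(t)\le Ce^{-c\ell}V(t).$$
For large $\ell$ this forces $V(t)=0$. Since also $y_+\le d$, we conclude that $\gamma y_+\le\min(\gamma/\beta,Y)+\varepsilon+C_\varepsilon\gamma$.

*Step 4. The lower bound.* Suppose that $y_+<t:=(\min(\gamma/\beta,Y)-3\varepsilon)/\gamma$. Put $L=\varepsilon/\gamma$ and suppose that $L>2$. Choose a $G$-invariant set $U\subset\Gamma$, of area fraction $\theta>0$, with
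$$f(\theta)-P(U)/|\Gamma|\ge(Y-\varepsilon)\theta.$$
Add the column $U\times(t,t+L)$ to $E$. Add to $\mathbf B$ the solenoidal field
$$\zeta(y)j\,\mathbf e-\dot\zeta(y)\nabla\Delta^{-1}j,\qquad j=m(h)(\chi_U-\theta),\quad h=h(\theta),$$
where $\zeta$ is a cut-off function supported in $(t,t+L)$, equal to $1$ on $(t+1,t+L-1)$, with $|\dot\zeta|\le2$.

Away from the ends of the column, the new induction is $(h+m(h))\mathbf e$ in the column and $h\mathbf e$ outside it, up to the term $\nabla w$ estimated in Lemma 2.2. Since $W^*((h+m(h))\mathbf e)=\frac12h^2+hm(h)-\Psi(h)$, the horizontal mean of the magnetic density in (2.3) for this field is
$$\tfrac12h^2+\theta\big(hm(h)-\Psi(h)\big)-\tfrac12\mu_1^2+p_0\theta=-f(\theta).$$
On the column $\gamma y\le Y-2\varepsilon$. The energy therefore changes by at most
$$L\Big(P(U)-|\Gamma|f(\theta)+|\Gamma|\theta(Y-2\varepsilon)\Big)+C_\varepsilon\le-|\Gamma|\theta\varepsilon^2/\gamma+C_\varepsilon.$$
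This is negative for $\gamma$ smaller than some $\gamma_\varepsilon>0$, contradicting minimality. Thus $\gamma y_+\ge\min(\gamma/\beta,Y)-3\varepsilon$ for $\gamma<\gamma_\varepsilon$. For $\gamma\ge\gamma_\varepsilon$ the lower bound in the theorem is trivial once $C_\varepsilon\ge Y/\gamma_\varepsilon$. Renaming $\varepsilon$ completes the proof. ∎

*Proof of Theorem 1.1(iii).* Let $\bar\gamma=CK^2(\mu_1-1)^4$ be the bound for $\gamma_*$ in part (i). For $\gamma>\bar\gamma$ the ground state is flat. For $\gamma\le\bar\gamma$, Theorem 1.2 with $\varepsilon=1$ shows that the interface lies in
$$\{-p_0\le\gamma y\le Y'\},$$
where $Y'=Y+1+C_\varepsilon\bar\gamma$. The walls are at $\gamma y=\pm\gamma/\beta$, so we may take $\alpha_*=\max(p_0,Y')$. ∎
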